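\documentclass[11pt,letterpaper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[capitalise,nameinlink,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\crefname{claim}{Claim}{Claims}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\Pre}{\mathrm{Pre}}
\newcommand{\Post}{\mathrm{Post}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\corr}{\mathrm{corr}}
\newcommand{\Cube}{\mathrm{Cube}}

\begin{document}

\begin{center}
{\huge Lower Bounds for\\[2mm] Read-Once Linear Branching Programs}\\[8mm]
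{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}\noindent
A linear branching program queries parities of its input bits. It is \emph{read-once} if the parities along every path are linearly independent. We prove an exponential lower bound for an explicit Boolean function in this model, resolving a problem left open by Gryaznov, Pudl\'ak and Talebanfard. Earlier bounds required the program to be \emph{strongly} read-once. We show that (1) every read-once program that tests whether $y=x^3$ in a field of characteristic two has size $\Omega(2^{n/8})$; and (2) \emph{weakly} read-once programs need exponential size even to correlate with $\Tr(x^7)$. A superpolynomial version of the second bound holds for up to $(1/2-\varepsilon)\log n$ passes over the input.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every read-once model of computation raises the same question:
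\begin{center}
\textit{How much must an algorithm remember if it may never ask for the same information twice?}
\end{center}
For branching programs that query single bits, exponential lower bounds date back to the 1980s~\cite{Zak84,Weg88}. This paper concerns programs that query \emph{parities}. Here, asking twice means asking for a sum of parities whose values were obtained earlier. Gryaznov, Pudl\'ak and Talebanfard~\cite{GPT22} proposed this model as a common generalisation of read-once branching programs and parity decision trees. Their lower bound for Boolean functions, and all later ones known to us, need a further restriction on the program. We show how to do without it.

\paragraph{Linear branching programs.}
A \emph{linear branching program} $\Pi$ on $\F_2^n$ is a directed acyclic graph with a single source $s$, whose sinks are labelled $0$ or $1$. Each inner node $v$ carries a query $q_v\in\F_2^n$ and has two outgoing edges, labelled $0$ and $1$. On input $x$, the computation starts at $s$, leaves each inner node $v$ along the edge labelled $\ip{q_v}{x}$, and outputs the label $\Pi(x)$ of the sink it reaches. The \emph{size} of $\Pi$ is its number of nodes.

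If $v$ is reachable from $u$, let $\Span(u,v)$ be the span of the queries $q_w$ over all nodes $w\neq v$ that lie on some path from $u$ to $v$. Put $\Pre(v)\coloneqq\Span(s,v)$, and let $\Post(v)$ be the span of the queries at $v$ and its descendants. Following~\cite{GPT22}, the program is
\begin{enumerate}[noitemsep]
\item \emph{read-once} if the queries along every path are linearly independent;
\item \emph{weakly read-once} if $q_v\notin\Pre(v)$ for every inner node $v$;
\item \emph{strongly read-once} if it is read-once and $\Pre(v)\cap\Post(v)=\{0\}$ for every $v$.
\end{enumerate}
Each class contains the next. The three notions coincide when all queries are single bits. For strongly read-once programs, explicit lower bounds of $2^{n-o(n)}$ are known~\cite{CL23,Li23,LZ24}. To our knowledge, no superpolynomial bound for an explicit Boolean function was known in either of the two larger classes. This is the problem left open in~\cite{GPT22}.

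\begin{question}\label{q:main}
Does some explicit Boolean function require read-once linear branching programs of superpolynomial size? Is this true at least for weakly read-once programs?
\end{question}

We give two positive answers: a worst-case bound for all read-once programs (\cref{sec:first}), and an average-case bound for weakly read-once programs (\cref{sec:second}).

\subsection{First result: Lower bound for all read-once programs}\label{sec:first}

Throughout, we identify the field $\F_{2^m}$ with $\F_2^m$ through a basis. The choice does not matter, because the model is invariant under linear changes of coordinates. For $n=2m$, define $\Cube_n\colon\F_{2^m}\times\F_{2^m}\to\{0,1\}$ by
\[
\Cube_n(x,y)=1\quad\iff\quad y=x^3.
\]

\begin{restatable}{theorem}{ThmMain}\label{thm:main}
Every read-once linear branching program computing $\Cube_n$ has size at least $2^{n/8}/11$. More generally, a read-once program of size $S$ that accepts only $1$-inputs of $\Cube_n$ accepts at most an $11S\cdot2^{-n/8}$ fraction of them.
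\end{restatable}

One step of the proof resembles an idea that Besselman, G\"o\"os, Guo, Maystre and Yuan~\cite{BGGMY24} used to prove direct sum theorems for parity decision trees. As long as a sequence of parity queries yields no \emph{pure} constraint on some part of the input, its answers can be replaced by coin flips. Here, that part of the input corresponds to whatever the program has read so far.

\subsection{Second result: Correlation bounds for weakly read-once programs}\label{sec:second}

Let $\corr(f,\Pi)\coloneqq|\E_x(-1)^{f(x)+\Pi(x)}|$, where $x$ is uniform. Write $\Tr$ for the trace to $\F_2$, and for $r\geq1$ define $f_r\colon\F_{2^n}\to\F_2$ by
\[
f_r(x)\coloneqq\Tr\big(x^{2^{r+2}-1}\big).
\]
In particular $f_1(x)=\Tr(x^7)$, which is a cubic polynomial in the bits of $x$.

\begin{restatable}{theorem}{ThmWeak}\label{thm:weak}
Every weakly read-once linear branching program $\Pi$ of size $S$ satisfies
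\[
\corr(f_1,\Pi)\leq\sqrt{6(n+1)S}\cdot2^{-n/12}.
\]
\end{restatable}

The method also handles programs that read their input several times. Call a path from $u$ to $w$ a \emph{pass} if $q_v\notin\Span(u,v)$ for each of its nodes $v\neq w$. A program makes \emph{$r$ passes} if every source-to-sink path is a concatenation of at most $r$ passes. The passes may use unrelated queries, and their endpoints may depend on the path. Making one pass is the same as being weakly read-once.

\begin{restatable}{theorem}{ThmPasses}\label{thm:passes}
Every linear branching program $\Pi$ of size $S$ that makes $r$ passes satisfies
\[
\corr(f_r,\Pi)\leq4S^{2r}\cdot2^{-n/(r4^{r+1})}.
\]
\end{restatable}

Constant correlation therefore requires superpolynomial size whenever $r\leq(1/2-\varepsilon)\log n$ for a constant $\varepsilon>0$. (Logarithms are to base $2$.)

\paragraph{Comparison of main results.}
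\cref{thm:main} covers the larger class of read-once programs, whereas \cref{thm:weak} tolerates error. The function $\Cube_n$ cannot serve both purposes, since randomness makes it easy. Here a randomised program of size $S$ is a distribution over programs of size at most $S$.

\begin{restatable}{lemma}{LemSep}\label{lem:sep}
The two kinds of one-sided error are exponentially far apart for $\Cube_n$:
\begin{enumerate}[noitemsep]
\item Some randomised strongly read-once program of size $4n+2$ accepts every $1$-input with probability $1$, and every $0$-input with probability $1/2$.
\item Every randomised read-once program that accepts each $1$-input with probability at least $1/2$, and never accepts a $0$-input, has size at least $2^{n/8}/22$.
\end{enumerate}
\end{restatable}

\subsection{Related work}

\paragraph{Linear branching programs.}
Decision diagrams with parity tests were studied by Sieling~\cite{Sie02}, who proved lower bounds for variants in which the tests are fixed in advance. The closest work to ours is~\cite{GPT22}. It introduced \emph{directional affine extractors} and used them to prove an average-case bound of $2^{n/3-o(n)}$ for strongly read-once programs. Chattopadhyay and Liao~\cite{CL23} and Li~\cite{Li23} raised this to $2^{n-o(n)}$ by means of sumset extractors. Li and Zhong~\cite{LZ24} obtained such size bounds with exponentially small correlation. Our exponents are smaller than theirs, but they hold in the larger models. The use of directional derivatives in \cref{thm:weak} follows~\cite{GPT22}.

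\paragraph{Parity decision trees.}
Cohen and Shinkar~\cite{CS16} proved average-case size bounds for parity decision trees from affine extractors. From~\cite{BGGMY24} we borrow the bound on the bias of an affine subspace by the largest Fourier coefficient (\cref{lem:fourier}). That paper also simulates queries by coin flips (compare \cref{lem:coins}), but does not consider branching programs. The algebraic properties of our hard functions are of a standard kind; see~\cite{Nyb93} for $x^3$, \cite{BK12} for $\Tr(x^7)$, and~\cite{PR04} for sets that evade subspaces. We include proofs of what we need.

\paragraph{Ordinary branching programs.}
Okolnishnikova~\cite{Oko91} used the sparse sets given by error-correcting codes to prove lower bounds for read-$k$-times programs. Borodin, Razborov and Smolensky~\cite{BRS93} cut a computation into segments according to the variables that \emph{could} be read between two nodes. Our phases in \cref{sec:phases} adapt their decomposition. The repeated use of Cauchy--Schwarz in \cref{sec:corr} is the method of Babai, Nisan and Szegedy~\cite{BNS92}; see also~\cite{VW08}.

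\paragraph{Proof complexity.}
A weakly read-once program that finds a falsified clause of an unsatisfiable CNF yields a refutation in resolution over parities~\cite{GPT22}. Lower bounds for that system were proved in the regular and bounded-depth cases~\cite{EGI24,AI25}, and recently without restriction~\cite{Bra26}. These results concern search problems. We do not know how to derive a bound for a Boolean function from them.

\subsection{Open question: Average-case hardness for all read-once programs}

We do not obtain a correlation bound for general read-once programs. It would be interesting to decide whether \cref{thm:weak} holds for all of them. By \cref{lem:sep}, any proof must use a property that $\Cube_n$ lacks. Our proof of \cref{thm:main} also relies on exact linear independence, and we do not know how to allow even one dependent query per path. Finally, there remains a gap between our exponent $1/8$ and the exponent $1-o(1)$ known for strongly read-once programs.

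\section{Technical overview}

\paragraph{Warm-up: Strongly read-once programs.}
Fix a node $v$ of a strongly read-once program. Since $\Pre(v)\cap\Post(v)=\{0\}$, we can choose coordinates $x=(x',x'')$ so that everything before $v$ depends only on $x'$, and everything from $v$ onwards depends only on $x''$. The inputs that are accepted through $v$ then form a rectangle in these coordinates. It suffices to find a function that has no large monochromatic rectangle in any basis.

In the larger classes there need not be any such basis. Here are two small examples.
\begin{enumerate}
\item Query $x_1$ and then $x_2$. Depending on $x_2$, query either $x_3$ or $x_1+x_3$. This program is weakly read-once. At its second node, however, $x_1$ lies in both $\Pre$ and $\Post$.
\item Query $x_1$. Depending on the answer, query either $x_2$ or $x_3$. Merge all branches and query $x_2+x_3$. This program is read-once, but its last query lies in $\Pre$.
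\end{enumerate}
Repeating such steps can make both $\Pre(v)$ and $\Post(v)$ almost as large as the whole space.

\paragraph{What survives?}
In~\cite{BGGMY24}, a parity decision tree is run on several independent instances. A linear combination of its queries is \emph{pure} for an instance if it involves no other instance. On uniform inputs, the tree learns about an instance only when a new pure combination appears. All other answers are fair coins.

Something similar happens across time. Suppose that a path $\pi$ has led us to $v$, and let $W$ be the span of its queries. Later queries may involve forms from $W$, as in the first example. In a read-once program, however, no nonzero combination of the later queries on a single path lies \emph{in} $W$. So the rest of the computation is a sequence of fair coin flips, whichever path $\pi$ was taken. In particular, every continuation from $v$ is followed by some input consistent with $\pi$.

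\paragraph{How to use it?}
This gives us no control over \emph{which} input follows a given continuation, but it allows us to count. Let $A$ be the set of $1$-inputs, and suppose that $\pi$ leaves an affine subspace $P$ of dimension $d$. Each accepting continuation from $v$ claims its own point of $A\cap P$. If $A$ meets every $d$-dimensional subspace in about $2^{d/2}$ points or fewer, then $v$ has at most about $2^{d/2}$ accepting continuations.

Now forget $\pi$. Each of these continuations imposes about $d$ linear constraints on the input. If $A$ is well spread, then each is consistent with only a $2^{-d}$ fraction of $A$, roughly. So only about a $2^{-d/2}$ fraction of $A$ can be accepted through $v$. The graph of $x\mapsto x^3$ has both properties for $d\approx n/4$, and \cref{thm:main} follows.

\subsection{Beyond the worst case: Narrow and short segments}

In a weakly read-once program, stop at the last node $v$ where $\Pre(v)$ has codimension at least $k$. The part before $v$ is \emph{narrow}: it is unaffected by shifts $h\in\Pre(v)^\perp$. The part after $v$ may involve every linear form, but it is \emph{short}: each query enlarges $\Pre$, so at most $k$ queries remain.

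One application of Cauchy--Schwarz removes the narrow part. What is left is the correlation between a derivative $f(x)+f(x+h)$ and a parity decision tree of depth $2k$. For $f=\Tr(x^7)$ and $h\neq0$, this derivative is a quadratic of nearly full rank, and the correlation is tiny. For $r$ passes we take $r$ derivatives.

\section{Lower bound for read-once programs}\label{sec:main}

This section proves our first result.

\ThmMain*

A path is a sequence of labelled edges, and $|\pi|$ denotes its length. Let $X_\pi$ be the set of inputs consistent with $\pi$, meaning that $\ip{q_v}{x}=b$ whenever $\pi$ leaves $v$ along the edge labelled $b$. In a read-once program, $X_\pi$ is a nonempty affine subspace of codimension $|\pi|$.

We use two Fourier-analytic facts here and in \cref{sec:corr}. Both are proved in \cref{app:fourier}. For $\Phi\colon\F_2^n\to\mathbb{R}$, write $\widehat\Phi(a)\coloneqq\E_x[\Phi(x)(-1)^{\ip{a}{x}}]$. For a function $f$ with values in $\F_2$, write $D_hf(x)\coloneqq f(x)+f(x+h)$.

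\begin{restatable}{lemma}{LemFourier}\label{lem:fourier}
Let $\Phi\colon\F_2^n\to\mathbb{R}$, and let $L$ be an affine subspace of codimension $c\geq 0$. Then
\[
\big|\E[1_L\Phi]\big|\leq\max_a|\widehat\Phi(a)|
\qquad\text{and}\qquad
\big|\E[1_L\Phi]-2^{-c}\E[\Phi]\big|\leq\max_{a\neq0}|\widehat\Phi(a)|.
\]
\end{restatable}

\begin{restatable}{lemma}{LemDeriv}\label{lem:deriv}
Let $r\geq0$, let $\beta\in\F_{2^m}$ be nonzero, and let $h_1,\dots,h_r\in\F_{2^m}$ be linearly independent over $\F_2$. Put $Q\coloneqq D_{h_1}\cdots D_{h_r}\Tr(\beta x^{2^{r+2}-1})$. Then every Fourier coefficient of $(-1)^Q$ has absolute value at most $2^{r+1-m/2}$.
\end{restatable}

\subsection{Step 1: The future is a sequence of coin flips}

The next lemma is the case of the simulation in~\cite{BGGMY24} where no pure constraint arises.

\begin{lemma}\label{lem:coins}
In a read-once program, let $\pi$ be a path from the source to a node $v$, and let $\sigma$ be any path starting at $v$. If $x$ is uniform in $X_\pi$, then $\Pr[x\in X_\sigma]=2^{-|\sigma|}$.
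\end{lemma}
\begin{proof}
Let $W$ and $W'$ be the spans of the queries on $\pi$ and $\sigma$. The concatenation $\pi\sigma$ is a path, so $\dim W'=|\sigma|$ and $W\cap W'=\{0\}$. The set $X_\pi$ is a coset of $W^\perp$, and the linear forms that are constant on it are exactly those in $W$. Hence no nonempty sum of queries on $\sigma$ is constant on $X_\pi$. Their answers are therefore uniformly distributed in $\F_2^{|\sigma|}$.
\end{proof}

\subsection{Step 2: Few accepted inputs pass through any node}

For $A\subseteq\F_2^n$, let $M_A(d)$ be the maximum of $|A\cap L|$ over affine subspaces $L$ of dimension at most $d$.

\begin{lemma}\label{lem:count}
Suppose that $A$ contains no affine subspace of dimension greater than $t$, and let $t\leq d\leq n$. A read-once program of size $S$ that accepts only points of $A$ accepts at most
\[
S\cdot M_A(d)\cdot M_A(n-d+t)
\]
inputs.
\end{lemma}
\begin{proof}
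If $\rho$ is a path from the source to a $1$-sink, then $X_\rho\subseteq A$, and so
\begin{equation}\label{eq:long}
|\rho|\geq n-t.
\end{equation}
In particular, every accepting computation makes at least $n-d$ queries. Let $V$ be the set of nodes at which some path of length exactly $n-d$ from the source ends. Every accepting computation visits $V$. It thus suffices to show that each $v\in V$ is visited by at most $M_A(d)\cdot M_A(n-d+t)$ accepted inputs.

Fix $v\in V$, together with one path $\pi$ of length $n-d$ from the source to $v$. Let $\Sigma$ be the set of all paths from $v$ to a $1$-sink. For $\sigma\in\Sigma$, the set $X_\pi\cap X_\sigma$ is nonempty by \cref{lem:coins}. It is contained in $A$, because its points are accepted. These sets are pairwise disjoint: two distinct paths in $\Sigma$ leave some node along different edges. Since $\dim X_\pi=d$, we obtain
\[
|\Sigma|\leq|A\cap X_\pi|\leq M_A(d).
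\]
Applying \eqref{eq:long} to $\pi\sigma$ gives $|\sigma|\geq d-t$. Hence $\dim X_\sigma\leq n-d+t$ for every $\sigma\in\Sigma$.

Now take any accepted input whose computation visits $v$, whether along $\pi$ or not. It belongs to $A\cap X_\sigma$ for some $\sigma\in\Sigma$. The number of such inputs is at most
\[
\sum\nolimits_{\sigma\in\Sigma}|A\cap X_\sigma|\leq M_A(d)\cdot M_A(n-d+t).\qedhere
\]
\end{proof}

\subsection{Step 3: Conclusion}

Let $n=2m$ and $A\coloneqq\{(x,x^3):x\in\F_{2^m}\}$, so that $|A|=2^m$. We need one estimate for small subspaces and one for large subspaces.

\begin{claim}\label{claim:small}
The set $A$ contains no affine subspace of dimension $2$, and $M_A(d)\leq2^{d/2+1}$ for all $d$.
\end{claim}
\begin{proof}
Suppose that two distinct points of $A$ have sum $(a,b)$. Then $a\neq0$, and their first coordinates $x$ and $x+a$ are the two roots of $aX^2+a^2X+a^3+b$. So the sum determines the unordered pair. An affine plane contains two different pairs with the same sum, which proves the first assertion.

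If an affine subspace of dimension at most $d$ contains $N\geq2$ points of $A$, then their pairwise sums are distinct elements of a linear space of size at most $2^d$. Thus $N^2/4\leq\binom N2\leq2^d$.
\end{proof}

\begin{claim}\label{claim:large}
If $L$ is an affine subspace of codimension $c$, then $|A\cap L|\leq2^{m-c}+2^{m/2+1}$.
\end{claim}
\begin{proof}
Every nonzero linear form on $\F_{2^m}^2$ is $(x,y)\mapsto\Tr(\alpha x+\beta y)$ for some $(\alpha,\beta)\neq(0,0)$. The corresponding Fourier coefficient of $\Phi\coloneqq2^n\cdot1_A$ is
\[
\sum\nolimits_{x\in\F_{2^m}}(-1)^{\Tr(\alpha x+\beta x^3)}.
\]
This vanishes if $\beta=0$. Otherwise its absolute value is at most $2^{m/2+1}$, by \cref{lem:deriv} with $r=0$. Since $\E[1_L\Phi]=|A\cap L|$ and $\E[\Phi]=2^m$, the claim follows from \cref{lem:fourier}.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Apply \cref{lem:count} with $t\coloneqq1$ and $d\coloneqq\lceil m/2\rceil+1\leq m/2+3/2$. Subspaces of dimension at most $n-d+1$ have codimension at least $m/2$. Therefore
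\begin{align*}
M_A(d)&\leq2^{m/4+7/4}, &&\text{(\cref{claim:small})}\\
M_A(n-d+1)&\leq3\cdot2^{m/2}. &&\text{(\cref{claim:large})}
\end{align*}
As $3\cdot2^{7/4}<11$, the program accepts at most $11S\cdot2^{3m/4}=11S\cdot2^{-n/8}\cdot|A|$ inputs. If it accepts all of $A$, then $S\geq2^{n/8}/11$.
\end{proof}

\section{Correlation bounds part I: cutting into phases}\label{sec:phases}

In this section and the next, the program need not be read-once. We begin with two properties of $\Span$ that follow directly from its definition.
\begin{enumerate}[noitemsep,label=(P\arabic*)]
\item If $u,u',v',v$ occur in this order on a path, possibly with repetitions, then $\Span(u',v')\subseteq\Span(u,v)$.\label{p:mono}
\item If $v$ is reachable from $u$ and $v'$ is a child of $v$, then $\Span(u,v')$ contains both $\Span(u,v)$ and $q_v$.\label{p:step}
\end{enumerate}
Fix an integer $k$ with $1\leq k\leq n$. Call a pair $(u,v)$ \emph{narrow} if $v$ is reachable from $u$ and $\dim\Span(u,v)\leq n-k$. The pair $(u,u)$ is always narrow.

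\begin{definition}[Phases]
A \emph{phase} starting at a node $u$ on input $x$ runs as follows. Follow the computation from $u$ up to the last node $v$ for which $(u,v)$ is narrow. Then make $k$ more queries, stopping early if a sink is reached. We call $v$ the \emph{pivot} of the phase, and the node finally reached its \emph{end}. The first phase starts at the source, and each later phase starts at the end of the previous one.
\end{definition}

A phase that starts at a sink has that sink as both its pivot and its end.

\begin{lemma}\label{lem:phases}
If a program makes $r$ passes, then on every input its $r$-th phase ends at a sink.
\end{lemma}
\begin{proof}
Split the computation path into at most $r$ passes. Consider a pass from $u$ to $w$, and a phase that starts at a node $u'\neq w$ of this pass. We show that the phase ends at $w$ or later. By induction, the $i$-th phase then ends no earlier than the $i$-th pass, which proves the lemma.

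Let $v_0$ be the pivot, and let $v_1,v_2,\dots$ be the nodes that follow it. Suppose that the phase ends strictly before $w$. Then it does not reach a sink, so it ends at $v_k$, and all of $v_1,\dots,v_k$ lie on the pass strictly before $w$. By the choice of the pivot,
\[
\dim\Span(u',v_1)\geq n-k+1.
\]
For $1\leq j\leq k$, the definition of a pass and \ref{p:mono} give $q_{v_j}\notin\Span(u',v_j)$. By \ref{p:step}, the dimension therefore grows at each of these $k$ nodes. So $\dim\Span(u',v_{k+1})\geq n+1$, which is impossible.
\end{proof}

Next we describe the inputs that share a given phase. A parity decision tree is a linear branching program whose graph is a tree. We allow its leaves to carry real values.

\begin{lemma}\label{lem:factor}
Let $(u,v)$ be narrow and let $u'$ be any node. The indicator of the event ``the phase starting at $u$ has pivot $v$ and end $u'$\,'' is a product $g_{u,v}\cdot\tau_{u,v,u'}$ of $\{0,1\}$-valued functions, where
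\begin{enumerate}[noitemsep]
\item $g_{u,v}$ is invariant under shifts by a linear subspace of dimension at least $k$;
\item $\tau_{u,v,u'}$ is computed by a parity decision tree of depth at most $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g_{u,v}(x)=1$ if the computation started at $u$ on input $x$ visits $v$. In that case all queries made on the way lie in $\Span(u,v)$. So $x+h$ follows the same path for every $h\in\Span(u,v)^\perp$, and this subspace has dimension at least $k$.

To compute $\tau_{u,v,u'}(x)$, start at $v$ and make $k$ queries, stopping early at a sink. Output $1$ exactly when both of the following hold: the node reached is $u'$; and either $v$ is a sink, or the node $v'$ visited just after $v$ is such that $(u,v')$ is not narrow. If $g_{u,v}(x)=1$, then by \ref{p:mono} the second condition says precisely that $v$ is the pivot.
\end{proof}

\section{Correlation bounds part II: from phases to correlation}\label{sec:corr}

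We now show that $f_r$ is nearly orthogonal to the products supplied by \cref{lem:factor}, and then deduce \cref{thm:weak,thm:passes}.

\subsection{Removing the narrow segments}

For a real-valued function $\Phi$, write $\partial_h\Phi(x)\coloneqq\Phi(x)\Phi(x+h)$.

\begin{claim}\label{claim:cs}
Let $r\geq1$ and $\Phi\colon\F_2^n\to\mathbb{R}$. For each $i\in[r]$, let $g_i\colon\F_2^n\to\{0,1\}$ be invariant under shifts by a linear subspace $K_i$. If the $h_i\in K_i$ are uniform and independent, then
\[
\big|\E[\Phi g_1\cdots g_r]\big|^{2^r}\leq\E[g_1]\cdot\E_{h_1,\dots,h_r}\big|\E[\partial_{h_1}\cdots\partial_{h_r}\Phi]\big|.
\]
\end{claim}
\begin{proof}
Put $\Psi\coloneqq\Phi g_2\cdots g_r$. The invariance of $g_1$ gives $\E[g_1\Psi]=\E_x[g_1(x)\E_{h_1}\Psi(x+h_1)]$. By Cauchy--Schwarz,
\[
\big|\E[g_1\Psi]\big|^2\leq\E[g_1]\cdot\E_x\Big(\E_{h_1}\Psi(x+h_1)\Big)^2=\E[g_1]\cdot\E_{h_1}\E[\partial_{h_1}\Psi].
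\]
This proves the case $r=1$. For $r>1$, raise both sides to the power $2^{r-1}$. Jensen's inequality and $\E[g_1]\leq1$ yield
\[
\big|\E[g_1\Psi]\big|^{2^r}\leq\E[g_1]\cdot\E_{h_1}\big|\E[\partial_{h_1}\Phi\cdot\partial_{h_1}g_2\cdots\partial_{h_1}g_r]\big|^{2^{r-1}}.
\]
For fixed $h_1$, each $\partial_{h_1}g_i$ is $\{0,1\}$-valued and invariant under $K_i$. Apply the induction hypothesis to $\partial_{h_1}\Phi$, and bound $\E[\partial_{h_1}g_2]$ by $1$.
\end{proof}

\subsection{Removing the short segments}

\begin{lemma}\label{lem:corr}
Let $g_1,\dots,g_r\colon\F_2^n\to\{0,1\}$ each be invariant under shifts by some linear subspace of dimension at least $k$. Let $\tau\colon\F_2^n\to[-1,1]$ be computed by a parity decision tree of depth at most $\ell$. Then
\[
\big|\E[(-1)^{f_r}\tau g_1\cdots g_r]\big|^{2^r}\leq\E[g_1]\cdot\Big((2^r-1)2^{-k}+2^{2^r\ell+r+1-n/2}\Big).
\]
\end{lemma}
\begin{proof}
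Apply \cref{claim:cs} to $\Phi\coloneqq(-1)^{f_r}\tau$. The vector $h_i$ lies in the span of $h_1,\dots,h_{i-1}$ with probability at most $2^{i-1-k}$. So $h_1,\dots,h_r$ are linearly dependent with probability at most $(2^r-1)2^{-k}$. In that event we use $|\Phi|\leq1$.

Now fix linearly independent $h_1,\dots,h_r$. We have
\[
\partial_{h_1}\cdots\partial_{h_r}\Phi=(-1)^Q\tau',\qquad\text{where}\quad Q\coloneqq D_{h_1}\cdots D_{h_r}f_r\quad\text{and}\quad\tau'\coloneqq\partial_{h_1}\cdots\partial_{h_r}\tau.
\]
The function $\tau'$ is a product of $2^r$ shifts of $\tau$, so a parity decision tree of depth at most $2^r\ell$ computes it. The nonempty leaves of this tree partition $\F_2^n$ into at most $2^{2^r\ell}$ affine subspaces. On each such subspace $L$, the function $\tau'$ is a constant in $[-1,1]$, and
\[
\big|\E[1_L(-1)^Q]\big|\leq2^{r+1-n/2}
\]
by \cref{lem:fourier,lem:deriv}. Summing over the leaves gives the second term of the bound.
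\end{proof}

\subsection{Conclusion}

\ThmWeak*
\begin{proof}
Let $k\coloneqq\lfloor n/6\rfloor$. We may assume $k\geq1$, since otherwise the claimed bound exceeds $1$. By \cref{lem:phases}, the first phase always ends at a sink. Let $b(u')$ denote the label of a sink $u'$. For each node $v$ such that $(s,v)$ is narrow, put
\[
g_v\coloneqq g_{s,v}\qquad\text{and}\qquad\tau_v\coloneqq\sum\nolimits_{\text{sinks }u'}(-1)^{b(u')}\tau_{s,v,u'}.
\]
Then $(-1)^\Pi=\sum_vg_v\tau_v$ by \cref{lem:factor}. The functions $\tau_{s,v,u'}$ for different $u'$ make the same queries and have disjoint supports. So $\tau_v$ takes values in $\{-1,0,1\}$ and is computed by a parity decision tree of depth at most $k$. \cref{lem:corr} with $r=1$ and $\ell=k$ gives
\[
\big|\E[(-1)^{f_1}\tau_vg_v]\big|^2\leq\E[g_v]\cdot\big(2^{-k}+2^{2k+2-n/2}\big)\leq\E[g_v]\cdot6\cdot2^{-n/6}.
\]
A computation makes at most $n$ queries and hence visits at most $n+1$ nodes. Thus $\sum_v\E[g_v]\leq n+1$. By Cauchy--Schwarz over the at most $S$ nodes $v$,
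\[
\corr(f_1,\Pi)\leq\sqrt6\cdot2^{-n/12}\sum\nolimits_v\sqrt{\E[g_v]}\leq\sqrt{6(n+1)S}\cdot2^{-n/12}.\qedhere
\]
\end{proof}

\ThmPasses*
\begin{proof}
Let $k\coloneqq\lfloor n/(r2^{r+2})\rfloor$. Again the bound is trivial unless $k\geq1$. The \emph{trace} of an input is the sequence $(v_1,u_2,v_2,\dots,v_r,u_{r+1})$, where the $i$-th phase has pivot $v_i$ and end $u_{i+1}$. Set $u_1\coloneqq s$. There are at most $S^{2r}$ traces. By \cref{lem:phases}, the node $u_{r+1}$ is a sink, so the trace determines the output.

Fix a trace that occurs. By \cref{lem:factor}, the indicator of the inputs with this trace is $\tau g_1\cdots g_r$, where $g_i\coloneqq g_{u_i,v_i}$ and $\tau\coloneqq\prod_i\tau_{u_i,v_i,u_{i+1}}$. A parity decision tree of depth at most $\ell\coloneqq rk$ computes $\tau$. Since $2^r\ell\leq n/4$ and $k\leq n/4$, \cref{lem:corr} gives
\[
\big|\E[(-1)^{f_r}\tau g_1\cdots g_r]\big|^{2^r}\leq2^{r-k}+2^{r+1-n/4}\leq2^{r+2-k}.
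\]
Take $2^r$-th roots, and use $k>n/(r2^{r+2})-1$ and $(r+3)/2^r\leq2$. This shows that each trace contributes at most $4\cdot2^{-n/(r4^{r+1})}$ to the correlation. Summing over all traces completes the proof.
\end{proof}

\section{Separation: the two kinds of one-sided error}

It remains to prove the lemma that we used to compare the main results.

\LemSep*
\begin{proof}
For the first item, choose $\lambda\in\F_{2^m}$ uniformly, and accept $(x,y)$ if
\[
Q_\lambda(x,y)\coloneqq\Tr\big(\lambda(y+x^3)\big)=0.
\]
This always holds when $y=x^3$, and otherwise holds with probability $1/2$. Since $x^3=x\cdot x^2$ is a product of two $\F_2$-linear maps, $Q_\lambda$ has degree at most $2$ in the input bits. By Dickson's theorem~\cite[Theorem~6.30]{LN97}, there is a basis $z_1,\dots,z_n$ of linear forms in which
\[
Q_\lambda=z_1z_2+z_3z_4+\cdots+z_{2j-1}z_{2j}+(\text{an affine function})
\]
for some $j\geq 0$. The program queries $z_1,\dots,z_n$ in order. It remembers only the running sum and the most recent answer, so it needs at most four nodes per level and two sinks. It is strongly read-once because it reads a fixed basis in a fixed order.

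For the second item, every program in the support of the distribution accepts only $1$-inputs. By averaging, one of them accepts at least half of the $1$-inputs. \cref{thm:main} then gives $11S\cdot2^{-n/8}\geq1/2$.
\end{proof}

\appendix
\section{Appendix: Fourier estimates}\label{app:fourier}

\subsection{Bias on affine subspaces}

The first inequality below appears in the characterisation of parity discrepancy in~\cite{BGGMY24}.

\LemFourier*
\begin{proof}
Write $L=x_0+U^\perp$ with $\dim U=c$. Then $1_L(x)=2^{-c}\sum_{a\in U}(-1)^{\ip{a}{x+x_0}}$, and so
\[
\E[1_L\Phi]=2^{-c}\sum\nolimits_{a\in U}(-1)^{\ip{a}{x_0}}\widehat\Phi(a).
\]
The sum has $2^c$ terms, and the term for $a=0$ is $\E[\Phi]$. Both inequalities follow.
\end{proof}

\subsection{Derivatives of the hard functions}

For $u_1,\dots,u_d\in\F_{2^m}$, the \emph{Moore determinant} is
\[
\Delta(u_1,\dots,u_d)\coloneqq\det\big(u_j^{2^i}\big)_{0\leq i<d,\;1\leq j\leq d},
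\]
with value $1$ when $d=0$. It is nonzero exactly when $u_1,\dots,u_d$ are linearly independent over $\F_2$~\cite[Lemma~3.51]{LN97}.

\LemDeriv*
\begin{proof}
Let $d\coloneqq r+2$. We first note that for all $x,u_1,\dots,u_d\in\F_{2^m}$,
\begin{equation}\label{eq:moore}
\sum_{\omega\in\{0,1\}^d}\Big(x+\sum\nolimits_j\omega_ju_j\Big)^{2^d-1}
=\sum_{\omega\in\{0,1\}^d}\ \prod_{i=0}^{d-1}\Big(x^{2^i}+\sum\nolimits_j\omega_ju_j^{2^i}\Big)
=\Delta(u_1,\dots,u_d).
\end{equation}
Indeed, expand the product. A term that misses some $\omega_j$ is counted an even number of times and cancels. The remaining terms assign a different $u_j$ to each of the $d$ factors. They sum to the permanent of the matrix $(u_j^{2^i})$, which equals its determinant in characteristic two.

By \eqref{eq:moore}, the second derivative $D_yD_zQ(x)$ does not depend on $x$ and equals
\[
B(y,z)\coloneqq\Tr\big(\beta\,\Delta(h_1,\dots,h_r,y,z)\big).
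\]
Thus $D_yQ$ is an affine function with linear part $B(y,\cdot)$. It is balanced unless $B(y,\cdot)$ is identically zero. For every linear form $\lambda$, it follows that
\begin{equation}\label{eq:radical}
\Big(\E_x(-1)^{Q(x)+\lambda(x)}\Big)^2=\E_y\Big[(-1)^{\lambda(y)}\E_x(-1)^{D_yQ(x)}\Big]\leq\Pr_y\big[B(y,\cdot)\equiv0\big].
\end{equation}

To bound this probability, expand the determinant along its last column:
\[
\Delta(h_1,\dots,h_r,y,z)=\sum\nolimits_{i=0}^{r+1}c_i(y)\,z^{2^i}.
\]
Each minor $c_i$ is a polynomial in $y$ of degree at most $2^{r+1}$. In $c_0$, the coefficient of $y^{2^{r+1}}$ is $\Delta(h_1,\dots,h_r)^2$, which is nonzero. Since $\Tr(a^2)=\Tr(a)$ for all $a$, we can write
\[
B(y,z)=\Tr\big(R(y)\,z^{2^{r+1}}\big),\qquad\text{where}\quad R(y)\coloneqq\sum\nolimits_{i=0}^{r+1}\big(\beta c_i(y)\big)^{2^{r+1-i}}.
\]
The map $z\mapsto z^{2^{r+1}}$ is a bijection of the field, so $B(y,\cdot)\equiv0$ exactly when $R(y)=0$. The summand with $i=0$ has degree $2^{2r+2}$, and all other summands have smaller degree. Hence $R$ is a nonzero polynomial with at most $2^{2r+2}$ roots. The right-hand side of \eqref{eq:radical} is therefore at most $2^{2r+2-m}$, and we conclude by taking square roots.
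\end{proof}

\end{document}
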